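\documentclass[a4paper]{amsart}

\usepackage{amsmath, amssymb, amsthm, mathtools, stmaryrd}
\usepackage[shortlabels]{enumitem}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\Sp}{\mathbb{S}}
\newcommand*{\SO}{\mathsf{SO}}
\newcommand*{\Grass}{\operatorname{Gr}_2^+(\R^4)}
\newcommand*{\Stief}{V_2(\R^4)}
\newcommand*{\AG}{\mathcal{AG}}
\newcommand*{\M}{\mathcal{M}}
\newcommand*{\Emb}{\mathcal{E}}
\newcommand*{\Imm}{\mathcal{I}}
\newcommand*{\Leg}{\mathcal{L}}
\newcommand*{\Pol}{\mathcal{P}}
\newcommand*{\Sel}{\mathcal{S}}
\newcommand*{\V}{\mathbf{V}}
\newcommand*{\dd}{\mathrm{d}}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Width}{Width}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclarePairedDelimiter\DBrack{\llbracket}{\rrbracket}

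\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{The width of the Gauss map area of surfaces in $\Sp^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the value of Rivi\`ere's four-dimensional min-max problem for the area of the Gauss maps of immersed surfaces in $\Sp^3$. In every genus $g\ge1$ the width is $4\pi^2+4\pi(g-1)$. It is attained only for $g=1$, where it is the area of the Gauss map of the Clifford torus.

We then show that both this width and the lower bound $4\pi(1+g)$ of Orriols and Rivi\`ere are instances of contact rigidity: they persist among all Legendrian surfaces isotopic to the Legendrian Gauss map of an embedding. In a Legendrian regular homotopy class, by contrast, the infimum of the area is $4\pi|g-1|$. This answers a question of the same authors.
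\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected oriented surface of genus $g$, and let $\phi:\Sigma\to\Sp^3$ be an immersion with unit normal $\nu$ and principal curvatures $\kappa_1,\kappa_2$. Its Gauss map $G_\phi=\phi\wedge\nu$ is a Lagrangian immersion into the Grassmannian $\Grass\cong\Sp^2\times\Sp^2$, with area
\[
\AG(\phi)=\int_\Sigma\sqrt{(1+\kappa_1^2)(1+\kappa_2^2)}\,\dd\!\vol_\phi .
\]
Starting from the Chern--Lashof inequality \cite{CL}, Orriols and Rivi\`ere \cite{OR} proved the sharp bound
\begin{equation}\label{eq:OR}
\AG(\phi)\ge4\pi(1+g).
\end{equation}
They also showed that the Gauss maps of a minimizing sequence of embeddings split into $g+1$ spheres of the form
\[
\Gamma_p=\{p\wedge z: z\in\Sp^3\cap p^\perp\},\qquad p\in\Sp^3,
\]
of which exactly one is positively oriented. In $\Sp^2\times\Sp^2$ the sphere $\Gamma_p$ is the graph of a rotation $R_p$, and $p\mapsto R_p$ is the double cover $\Sp^3\to\SO(3)$. The rotation given by the positive sphere is called the \emph{polarization}.

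The purpose of that analysis was to set up a min-max problem proposed by Rivi\`ere \cite{Ri}. One considers four-dimensional families of immersions which become minimizing at the boundary, with a polarization of nonzero degree, and one minimizes the largest value of $\AG$ in the family. The interest of this width comes from the inequality
\begin{equation}\label{eq:AGW}
\AG(\phi)\le2\,\mathcal W(\phi)+4\pi(g-1),\qquad \mathcal W(\phi)=\int_\Sigma\Bigl(1+\tfrac14(\kappa_1+\kappa_2)^2\Bigr)\dd\!\vol_\phi ,
\end{equation}
which compares $\AG$ with the Willmore energy. For the scheme to detect the Willmore bound $2\pi^2$, the width in genus one has to be $4\pi^2$, the area of the Gauss map of the Clifford torus.

According to \cite[Section 1.3]{OR}, such families exist for every $g\ge1$, and the width exceeds $4\pi(1+g)$ provided that the splitting into spheres extends to immersions. To our knowledge its value was not known for any $g$. In this paper we determine it for all $g$, and we show that the answer is a property of a Legendrian isotopy class.

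\subsection{Main results}

The Stiefel manifold $\Stief=\{(a,b)\in\Sp^3\times\Sp^3:a\cdot b=0\}$ is the unit cotangent bundle of $\Sp^3$, with contact form $b\cdot\dd a$. A Legendrian immersion $\Lambda=(a,b):\Sigma\to\Stief$ projects to a Lagrangian immersion $G=a\wedge b$ of the same area. The basic example is the Legendrian Gauss map $\Lambda_\phi=(\phi,\nu)$. We work with three classes:
\begin{align*}
\Emb_g&:=\{\Lambda_\phi:\phi\text{ is an embedding}\},\qquad
\Imm_g:=\{\Lambda_\phi:\phi\text{ is an immersion}\},\\
\Leg_g&:=\{\Lambda:\Lambda\text{ is isotopic through Legendrian embeddings to an element of }\Emb_g\}.
\end{align*}
For $\Lambda\in\Leg_g$ the map $a$ is only a wave front, and may have singularities.

Unless stated otherwise, varifolds are oriented. Let $\V$ be the varifold limit of the maps $G_j$ for a sequence in one of these classes with area tending to $4\pi(1+g)$. We show in Proposition~\ref{prop:polarization} that the positively oriented part of $\V$ is carried by a unique sphere $\Gamma_p$. Hence the polarization $\Pol(\V):=R_p$ is defined without further assumptions.

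\begin{defn}\label{def:admissible}
Let $\mathcal C$ be one of the three classes. An \emph{admissible family} in $\mathcal C$ consists of a compact $4$-dimensional polyhedron $X$, a nowhere dense subpolyhedron $\partial X$, and a continuous map $y\in X\setminus\partial X\mapsto\Lambda_y\in\mathcal C$, such that:
\begin{enumerate}[(i)]
\item the varifolds of the maps $G_y$ extend to a continuous family $(\V_y)_{y\in X}$, with mass $4\pi(1+g)$ for $y\in\partial X$;
\item for some $\zeta\in H_4(X,\partial X;\Z)$, the map $y\mapsto\Pol(\V_y)$ sends $\partial\zeta$ to a nonzero element of $H_3(\SO(3);\Z)$.
\end{enumerate}
We denote by $\Width(\mathcal C)$ the infimum of $\sup_y\Area(\Lambda_y)$ over all admissible families.
\end{defn}

Continuity of $\Lambda_y$ refers to the smooth topology. In $\Imm_g$ one may instead ask only that $\phi_y$ and $G_y$ be continuous as varifolds, as in \cite{OR}; our results hold with either convention. The width introduced by Rivi\`ere is $\Width(\Imm_g)$.

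\begin{thm}\label{thm:width}
For every $g\ge1$,
\[
\Width(\Imm_g)=\Width(\Emb_g)=4\pi^2+4\pi(g-1).
\]
For $g=1$ the width is attained by the M\"obius images of the Clifford torus, and every admissible family in $\Imm_1$ which attains it contains a torus congruent to $\Sp^1(r)\times\Sp^1(\sqrt{1-r^2})$ for some $r$. For $g\ge2$ no admissible family in $\Imm_g$ attains it.
\end{thm}

Thus the scheme does find the Clifford torus. In higher genus it does not produce a new minimal surface: the width is approached by the Clifford torus with $g-1$ vanishing handles, each of which costs $4\pi$.

Our second result extends both levels of the problem to Legendrian surfaces which are not Gauss maps.

\begin{thm}\label{thm:legendrian}
Every $\Lambda\in\Leg_g$ satisfies
\begin{equation}\label{eq:legendrian}
\Area(\Lambda)\ge4\pi(1+g),
\end{equation}
and equality forces $g=0$ and $G(\Sigma)=\Gamma_p$ for some $p$. Moreover, for every $g\ge1$,
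\[
\Width(\Leg_g)=4\pi^2+4\pi(g-1).
\]
\end{thm}

Hamiltonian isotopies of $\Grass$ lift to contact isotopies of $\Stief$. In particular, \eqref{eq:OR} holds for every Hamiltonian image of the Gauss map of an embedding.

In \cite[Section 1.4]{OR} it is asked how small the area can be among Lagrangian immersions which are exact regularly homotopic to a Gauss map. Exact regular homotopies of $G_\phi$ are the projections of Legendrian regular homotopies of $\Lambda_\phi$, so the next theorem answers this question. It shows that for $g\ge1$ the bound \eqref{eq:legendrian} drops by exactly $8\pi$ once the Legendrian surface may cross itself.

\begin{thm}\label{thm:flexible}
For any immersion $\phi:\Sigma\to\Sp^3$, the infimum of the area among the maps homotopic to $\Lambda_\phi$ through Legendrian immersions is $4\pi|g-1|$.
\end{thm}

\subsection{Main ideas of the proof}

Write $\Area(\Lambda)=2\M(\Lambda)+4\pi(g-1)$. The two levels above become $\M=4\pi$ and $\M=2\pi^2$, in every genus. The quantity $\M$ bounds the area of the positively oriented part of each parallel front $a\cos t+b\sin t$, but not the area of the whole front.

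The main step is to extract from these fronts a function $u:\Sp^3\to\R$ with $|\nabla u|=1$, each of whose level sets is made of positively oriented pieces and uses each point of $\Sigma$ at most once. We call $u$ a \emph{selector}. Its level sets have area at most $\M$. The existence of a selector already implies \eqref{eq:legendrian}, and when $\M$ is close to $4\pi$ the selector is close to the distance from a point, which determines the polarization.

For an immersion we take the distance to the image, with a sign given by the winding number \emph{modulo $2$}. For $\Lambda\in\Leg_g$ there is no useful distance function. There we obtain $u$ from the minimax of a generating function, and the orientation is controlled by the vanishing of a Maslov index. The same index computation bounds $u$ independently of the isotopy leading to $\Lambda$. Taking an infimum over isotopies then gives a choice of $u$ which is continuous on a double cover of $\Leg_g$.

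An admissible family thus yields a five-parameter family of level sets in $\Sp^3$. A min-max argument for the Allen--Cahn energy shows that their areas cannot stay below $2\pi^2$. No regularity theory for area-critical Legendrian surfaces is needed.

\subsection{Relation to the Willmore problem}

The last step follows the strategy of Marques and Neves \cite{MN}: parallel surfaces, a degree which excludes great spheres, and Urbano's theorem \cite{Ur}. The bound of the area of parallel surfaces by $\mathcal W$ goes back to Ros \cite{Ro}. Min-max for the Allen--Cahn energy was developed by Guaraco \cite{Gu}, and Hiesmayr \cite{Hi2} identified the solutions of index five on $\Sp^3$ and the fifth width of that energy. What is new here is the passage from the Gauss map area of arbitrary immersed or Legendrian families to a problem for functions on $\Sp^3$. Through \eqref{eq:AGW} the argument also recovers the Willmore inequality; see Remark~\ref{rmk:willmore}. For tori, Ni and Wang \cite{NW} recently proved that inequality in every codimension by a different method.

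\subsection{Gauss maps in contact geometry}

Graph selectors for Lagrangian submanifolds of cotangent bundles are due to Chaperon, Sikorav, Viterbo and Oh \cite{Ch,Si,V3,Oh}. Generating families in spherical cotangent bundles were studied by Pushkar \cite{Pu}. A sharp area bound under Hamiltonian isotopy in $\Sp^2\times\Sp^2$, for the product of two equators, was obtained from Floer theory and integral geometry by Iriyeh, Ono and Sakai \cite{IOS}. Theorem~\ref{thm:flexible} is an application of Gromov's $h$-principle for Legendrian immersions \cite[Chapter 16]{EM}.

\subsection{Structure of the paper}

Section~\ref{sec:prelim} contains the pointwise computations. In Section~\ref{sec:selectors} we introduce selectors, define the polarization, and treat immersions. In Section~\ref{sec:legendrian} we construct selectors on $\Leg_g$ and prove \eqref{eq:legendrian}. Section~\ref{sec:optimality} contains the upper bound for the width and the proof of Theorem~\ref{thm:flexible}. In Section~\ref{sec:lower} we prove the lower bound for the width and complete the proofs of Theorems~\ref{thm:width} and~\ref{thm:legendrian}.

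\section{Preliminaries}\label{sec:prelim}

\subsection{Angles of a Legendrian plane}

The contact hyperplane at $(a,b)\in\Stief$ consists of the pairs $(v,w)$ with $v,w\in\{a,b\}^\perp$, and it projects isometrically onto $T_{a\wedge b}\Grass$. We orient $\{a,b\}^\perp$ so that $(e_1,e_2)$ is positive when $(a,b,e_1,e_2)$ is, and denote its area form by $\det$.

The map $(v,w)\mapsto-w+iv$ identifies Legendrian planes with Lagrangian planes of $\{a,b\}^\perp\otimes\C$. Every unitary $2\times2$ matrix can be written as $O\operatorname{diag}(e^{i\theta_1},e^{i\theta_2})O'$ with $O,O'\in\SO(2)$. Hence an oriented Legendrian plane has a positive orthonormal basis
\begin{equation}\label{eq:basis}
(\sin\theta_i\,e_i,\,-\cos\theta_i\,e_i),\qquad i=1,2,
\end{equation}
with $(e_1,e_2)$ positive and orthonormal. The quantities
\[
k:=\cos(\theta_1-\theta_2),\qquad \beta:=\theta_1+\theta_2\in\R/2\pi\Z
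\]
are smooth functions of the oriented plane. Indeed $e^{i\beta}$ is its complex determinant, and $k$ is the value on it of
\[
\Omega\bigl((v,w),(v',w')\bigr):=\det(v,v')+\det(w,w').
\]
The form $\Omega$ is the K\"ahler form $\omega_++\omega_-$ of $\Grass$ in the notation of \cite{OR}. It calibrates the spheres $\Gamma_p$, which have area $4\pi$ and which we orient by $k=1$.

For $\Lambda_\phi$ we may take $\theta_i\in(0,\pi)$ with $\cot\theta_i=\kappa_i$; in particular $\beta$ is real-valued. If $\mu$ denotes the area measure induced on $\Sigma$ by $\Lambda$, then in this case $\dd\!\vol_\phi=\sin\theta_1\sin\theta_2\,\dd\mu$ and $k\,\dd\mu=(1+\kappa_1\kappa_2)\,\dd\!\vol_\phi$. By Gauss--Bonnet and the closedness of $\Omega$,
\begin{equation}\label{eq:degree}
\int_\Sigma k\,\dd\mu=4\pi(1-g)
\end{equation}
for every Legendrian immersion homotopic to some $\Lambda_\phi$. For such immersions,
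\begin{equation}\label{eq:M}
\M(\Lambda):=\int_\Sigma\frac{1+k}{2}\,\dd\mu\qquad\text{satisfies}\qquad \Area(\Lambda)=2\M(\Lambda)+4\pi(g-1).
\end{equation}
The arithmetic-geometric mean inequality gives $\M(\Lambda_\phi)\le\mathcal W(\phi)$, which is \eqref{eq:AGW}.

\subsection{Parallel fronts}

The geodesic flow $(a,b)\mapsto(a\cos t+b\sin t,-a\sin t+b\cos t)$ replaces $\theta_i$ by $\theta_i-t$. Set
\[
F(x,t):=a(x)\cos t+b(x)\sin t .
\]
Then $F\wedge\partial_tF=G$, and $\dd F$ sends the basis \eqref{eq:basis} to $\sin(\theta_i-t)e_i$. These vectors are orthogonal to the unit vector $\partial_tF$. Thus the signed Jacobian of $F:\Sigma\times\R\to\Sp^3$ with respect to $\dd\mu\,\dd t$ is
\begin{equation}\label{eq:J}
J(x,t)=\sin(\theta_1-t)\sin(\theta_2-t)=\tfrac12\bigl(k-\cos(\beta-2t)\bigr).
\end{equation}
Its positive part satisfies
\begin{equation}\label{eq:Jplus}
J_+(x,t)\le\frac{1+k}{2}\,\sin^2\Bigl(t-\frac\beta2\Bigr),
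\end{equation}
because the right hand side is nonnegative and exceeds $J$ by $\frac14(1-k)(1+\cos(\beta-2t))$. In particular,
\begin{equation}\label{eq:rho}
\rho(\Lambda):=\max_{t\in\R}\int_\Sigma\max\{J_+(x,t),J_+(x,-t)\}\,\dd\mu(x)\le\M(\Lambda).
\end{equation}
Note that $\rho$ is continuous under varifold convergence in $\Stief$.

\subsection{Minimizing sequences of embeddings}

We use the following result only to check that the families of Section~\ref{sec:optimality} are admissible.

\begin{thm}[{\cite[Theorem 1.3]{OR}}]\label{thm:OR}
Let $\phi_j$ be embeddings with $\AG(\phi_j)\to4\pi(1+g)$. Along a subsequence, $\phi_j(\Sigma)$ converges in the Hausdorff distance to a possibly degenerate round sphere $S$ with center $p_0$, and there are $p_1,\dots,p_g\in S$ with the following properties. The Gauss maps converge to $\Gamma_{p_0}-\sum_{i=1}^g\Gamma_{p_i}$ as currents and to $\sum_{i=0}^g\Gamma_{p_i}$ as unoriented varifolds. The measures $(\phi_j)_\#\mu_j$ converge to $\gamma_S+4\pi\sum_{i=1}^g\delta_{p_i}$, where $\gamma_S$ is the uniform measure of mass $4\pi$ on $S$.
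\end{thm}

The two limits give the difference and the sum of the multiplicities of the two orientations. Hence the oriented varifolds converge too, to $\Gamma_{p_0}$ with the positive orientation plus $\Gamma_{p_1},\dots,\Gamma_{p_g}$ with the negative one.

\section{Area of Gauss maps and selectors}\label{sec:selectors}

In this section all Legendrian immersions are homotopic to Legendrian Gauss maps, so that \eqref{eq:M} holds.

\subsection{Selectors and the polarization}

\begin{defn}
A $1$-Lipschitz function $u:\Sp^3\to\R$ is a \emph{selector} for $\Lambda$ if there is a Borel function $\sigma:\Sigma\to\{\pm1\}$ with the following property. For almost every $p\in\Sp^3$ there is $x\in\Sigma$ such that, with $t=\sigma(x)u(p)$,
\[
F(x,t)=p,\qquad \partial_tF(x,t)=\pm\nabla u(p),\qquad J(x,t)\ge0 .
\]
A \emph{weak selector} for $\Lambda$ is a uniform limit of selectors of Legendrian immersions which converge smoothly to $\Lambda$.
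\end{defn}

Let $u$ be a selector. Its range $I$ is an interval of length at most $\pi$. Apply the area formula to $(x,t)\mapsto F(x,\sigma(x)t)$ on the set of pairs occurring in the definition. For Borel functions $\varphi\ge0$ on $\R$ and $\psi\ge0$ on $\Grass$, with $\psi$ even, we obtain
\begin{equation}\label{eq:area-formula}
\int_{\Sp^3}\varphi(u)\,\psi(p\wedge\nabla u)\,\dd p\le\int_\Sigma\int_I\varphi(t)\,\psi(G(x))\,J_+(x,\sigma(x)t)\,\dd t\,\dd\mu(x).
\end{equation}

\begin{lemma}\label{lem:density}
Let $u$ be a weak selector for $\Lambda$ and let $\ell:=\max u-\min u\le\pi$. Then
\begin{equation}\label{eq:density}
u_\#\vol\le\rho(\Lambda)\,\dd t\qquad\text{and}\qquad 4\pi^2\le\M(\Lambda)\,(\ell+\sin\ell).
\end{equation}
In particular $\M(\Lambda)\ge4\pi$, that is, $\Area(\Lambda)\ge4\pi(1+g)$.
\end{lemma}

\begin{proof}
Both inequalities pass to the limit, so we may assume that $u$ is a selector. The first is \eqref{eq:area-formula} with $\psi=1$. For the second, take also $\varphi=1$ and use \eqref{eq:Jplus}. The left hand side is $2\pi^2$, and the integral of $\sin^2$ over an interval of length $\ell\le\pi$ is at most $(\ell+\sin\ell)/2$.
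\end{proof}

\begin{prop}\label{prop:polarization}
Let $u_j$ be weak selectors for $\Lambda_j$. Suppose that $\Area(\Lambda_j)\to4\pi(1+g)$ and that $G_j\to\V$ as varifolds. Then, along a subsequence,
\[
u_j-\min u_j\to\dist(\cdot,p_0)\quad\text{uniformly}
\]
for some $p_0\in\Sp^3$. The varifold $\V$ is concentrated on planes with $k=\pm1$. For any such limit $p_0$, the restriction $\V^+$ of $\V$ to $\{k=1\}$ satisfies
\begin{equation}\label{eq:bubble}
\int\psi\,\dd\|\V^+\|=\int_{\Gamma_{p_0}}\psi\,\dd\mathcal H^2\qquad\text{for every even }\psi\in C^0(\Grass).
\end{equation}
\end{prop}

\begin{proof}
By a diagonal argument we may assume that the $u_j$ are selectors. Since $\M(\Lambda_j)\to4\pi$, \eqref{eq:density} shows that their oscillations tend to $\pi$. A subsequential limit $u$ of $u_j-\min u_j$ is therefore a $1$-Lipschitz function with $u(p_0)=0$ and $u(-p_0)=\pi$ for some $p_0$. This forces $u=\dist(\cdot,p_0)$. The gradients converge weakly and have unit length, so they converge in $L^2$.

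By \eqref{eq:J} and \eqref{eq:Jplus},
\[
\int_0^\pi J_+\,\dd t=\frac12\int_0^\pi(k-\cos2t)_+\,\dd t=:\Theta(k)\le\frac\pi2\cdot\frac{1+k}{2},
\]
with equality only for $k=\pm1$. As $J$ is $\pi$-periodic in $t$, \eqref{eq:area-formula} gives in the limit
\begin{equation}\label{eq:limit}
\int_{\Sp^3}\psi(p\wedge\nabla u)\,\dd p\le\int\psi\,\Theta(k)\,\dd\V\le\frac\pi2\int\psi\,\frac{1+k}2\,\dd\V
\end{equation}
for even continuous $\psi\ge0$. For $\psi=1$ both ends equal $2\pi^2$. Hence $k=\pm1$ almost everywhere for $\V$. Applying \eqref{eq:limit} also to $\max\psi-\psi$, we see that equality holds for every $\psi$. Finally $p\wedge\nabla u=p_0\wedge z$ at the point $p=p_0\cos r+z\sin r$, so the left hand side is $\frac\pi2\int_{\Gamma_{p_0}}\psi$.
\end{proof}

By \eqref{eq:bubble}, $\V$ determines $\pm p_0$, and we set $\Pol(\V):=R_{p_0}$. Since $\V^+=\frac{1+k}{2}\V$, this is a continuous function on the set of such limits. In the setting of Theorem~\ref{thm:OR} it is the polarization of \cite{OR,Ri}.

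\subsection{Selectors for immersions}

Let $\phi$ be an immersion. Up to a global sign, there is a unique function $\operatorname{sgn}_\phi:\Sp^3\setminus\phi(\Sigma)\to\{\pm1\}$ which takes different values at two points exactly when a path joining them has odd intersection number with $\phi$. Define
\[
u_\phi:=\operatorname{sgn}_\phi\cdot\dist(\cdot,\phi(\Sigma)).
\]
This function is $1$-Lipschitz, because a segment between points of opposite sign meets $\phi(\Sigma)$. Moreover $|\nabla u_\phi|=1$ almost everywhere.

\begin{prop}\label{prop:immersions}
Both functions $\pm u_\phi$ are weak selectors for $\Lambda_\phi$. If $\phi_j$ and $\phi$ are immersions such that $\phi_j\to\phi$ and $G_{\phi_j}\to G_\phi$ as varifolds, then $\Lambda_{\phi_j}\to\Lambda_\phi$ as varifolds, and $u_{\phi_j}\to u_\phi$ uniformly for a suitable choice of signs.
\end{prop}

\begin{proof}
We begin with the second claim. Let $T$ be a subsequential limit of the integral cycles $(\Lambda_{\phi_j})_\#\DBrack{\Sigma}$. Consider the $2$-form $\alpha=\det(a,b,\dd a(\cdot),\dd a(\cdot))$ on $\Stief$, whose pullback by a Legendrian Gauss map is the area form of the immersion. For continuous $f$, the convergence $\phi_j\to\phi$ gives
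\[
T(f\alpha)=\int_\Sigma f(\phi,\nu)\,\dd\!\vol_\phi=(\Lambda_\phi)_\#\DBrack{\Sigma}(f\alpha).
\]
The form $\alpha$ is positive on the tangent planes of $\Lambda_\phi$, and $T$ is rectifiable. It follows that the restriction of $T$ to $\Lambda_\phi(\Sigma)$ is $(\Lambda_\phi)_\#\DBrack{\Sigma}$. The positivity of $\alpha$ also excludes cancellation, so this restriction has mass $\AG(\phi)=\lim\AG(\phi_j)$. Hence it is all of $T$, and the masses converge. Reshetnyak's continuity theorem now gives the varifold convergence in $\Stief$.

Every point of $\phi(\Sigma)$ is a limit of points of $\phi_j(\Sigma)$. Conversely, suppose that points $q_j\in\phi_j(\Sigma)$ stay at distance at least $3r>0$ from $\phi(\Sigma)$. Each point of $B_r(q_j)$ has a nearest point of $\phi_j(\Sigma)$ in $B_{2r}(q_j)$. Since $|J|\le1$, we get
\[
\vol(B_r(q_j))\le2\pi\,\mu_j\bigl(\phi_j^{-1}(B_{2r}(q_j))\bigr)\to0,
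\]
which is absurd. So the images converge in the Hausdorff distance. The currents $(\phi_j)_\#\DBrack{\Sigma}$ converge as well, so their linking numbers with any fixed pair of points outside $\phi(\Sigma)$ are eventually those of $\phi$. Thus $u_{\phi_j}\to u_\phi$ up to sign.

For the first claim it now suffices to show that $u_\phi$ is a selector when $\phi$ is self-transverse, since such immersions are dense. If $\phi(x)$ is a simple point, then $\operatorname{sgn}_\phi$ takes opposite values on the two sides of the surface near $\phi(x)$. Let $\sigma(x)$ be its value on the side of $\nu(x)$, and put $\sigma=1$ at multiple points.

Let $p\notin\phi(\Sigma)$ be a point of differentiability of $u_\phi$, and let $\phi(x)$ be a nearest point. All sheets through $\phi(x)$ are tangent to the same sphere around $p$, so $\phi(x)$ is simple. We have $p=F(x,t)$ with $t=\sigma(x)u_\phi(p)$, and $\nabla u_\phi(p)=\pm\partial_tF(x,t)$. The function $\langle p,\phi\rangle$ has a maximum at $x$, where its Hessian has eigenvalues $-(\cos t-\kappa_i\sin t)$. Therefore $\sin(\theta_i-t)\ge0$ for $i=1,2$, and $J(x,t)\ge0$.
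\end{proof}

\section{Selectors for Legendrian isotopy classes}\label{sec:legendrian}

The aim of this section is the following result.

\begin{prop}\label{prop:legendrian}
Every $\Lambda\in\Leg_g$ has a selector. Modulo additive constants, the selector can be chosen to depend continuously, in the uniform norm, on a point of a double cover of $\Leg_g$.
\end{prop}

\subsection{Minimax of generating functions}

Let $f:\Sp^3\to\R$ be smooth. Let $H=(H_s)_{s\in[0,T]}$ be a compactly supported Hamiltonian on $T^*\Sp^3$, piecewise smooth in $s$. A \emph{trajectory over $p$} is an orbit $(q(s),\xi(s))$ which starts on the graph of $\dd f$ and has $q(T)=p$. Its \emph{action} is
\[
f(q(0))+\int_0^T(\xi\cdot\dot q-H_s)\,\dd s .
\]
Transporting the tangent space of the graph by the linearized flow gives a path of Lagrangian subspaces $L_s$. The \emph{index} of the trajectory is the Maslov index of this path relative to the vertical subspaces.

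The time-$T$ image of the graph has a generating function quadratic at infinity \cite{Si}. Its fiberwise minimax is a continuous function $\Sel_Hf$ on $\Sp^3$ with the following standard properties \cite{Ch,V3,Th}; see also \cite{Oh}.
\begin{enumerate}[(a)]
\item $\Sel_Hf(p)$ is the action of a trajectory over $p$. If the image of the graph is transverse to $T_p^*\Sp^3$, this trajectory can be chosen of index zero.
\item $\Sel_Hf$ depends only on the image of the graph and on the action function on it.
\item $\Sel_Hf-\Sel_Kf\le\int_0^T\max(K_s-H_s)\,\dd s$.
\end{enumerate}
For the second part of (a), recall that the minimax of a Morse function which is quadratic at infinity is attained at a critical point with the same Morse index as the quadratic form. In general the difference of these two indices is the Maslov index, up to the sign convention \cite{V1}.

A contact isotopy $\psi_s$ of $\Stief$ with contact Hamiltonian $h_s$ is induced by the homogeneous Hamiltonian $H_s(q,\xi)=|\xi|\,h_s(q,\xi/|\xi|)$. The flow of $H$ preserves the Liouville form $\lambda=\xi\cdot\dd q$, and $\xi\cdot\dot q-H_s=0$ along its orbits.

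To define $\Sel_Hf$ in this case, fix a smooth $\chi:\R\to[0,1]$ which vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$, and let $H^\eta:=\chi(|\xi|/\eta)H$. Along the orbits of $H^\eta$ we have
\begin{equation}\label{eq:gronwall}
\Bigl|\frac{\dd}{\dd s}|\xi|\Bigr|\le C|\xi|
\end{equation}
with $C$ independent of $\eta$, because the cutoff Poisson-commutes with $|\xi|$. Thus the orbits starting on the graph stay in a bounded set, and by (b) we can cut off $H^\eta$ for large $|\xi|$ without ambiguity. By (c), the functions $\Sel_{H^\eta}f$ converge uniformly as $\eta\to0$. We call the limit $\Sel_Hf$. Again by (c), it is nonincreasing in $H$ and continuous along smooth families of homogeneous Hamiltonians.

\subsection{Construction of the selector}

Fix an embedding $\phi_0$. Choose $f$ so that $\phi_0(\Sigma)$ is the regular level set $\{f=0\}$, with normal $\nabla f/|\nabla f|$. Given a homogeneous Hamiltonian $H$, let $\Lambda:=\psi_T\circ\Lambda_{\phi_0}$. By continuation along the isotopy, starting from the values in $(0,2\pi)$, the angle $\beta$ of $\Lambda$ becomes a real-valued function.

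For $t\in\R$, let $f_t$ be the minimax function of the Hamiltonian $H$ followed by $t|\xi|$ for unit time. This corresponds to the isotopy followed by the geodesic flow for time $t$. The function $f_t(p)$ is continuous in $(t,p)$ and nonincreasing in $t$.

\begin{lemma}\label{lem:maslov}
If $f_t(p)=0$, then $(p,t)$ belongs to the compact set
\[
\mathcal K(\Lambda,\beta):=\{(F(x,t),t): J(x,t)\ge0,\ 0\le\beta(x)-2t\le2\pi\}.
\]
\end{lemma}

\begin{proof}
Take $\eta_n\to0$. By Sard's theorem and (a), there are points $p_n\to p$ and trajectories $\gamma_n$ over $p_n$ of the cut-off Hamiltonians, with transverse endpoint, index zero, and action $z_n\to0$.

For large $n$ the trajectory $\gamma_n$ stays in $\{|\xi|>2\eta_n\}$. Otherwise, by \eqref{eq:gronwall}, we would have $|\xi|=O(\eta_n)$ along all of $\gamma_n$, and the integral in the action would be $O(\eta_n)$. Both $f$ and $\dd f$ would then tend to zero at the initial points, whereas $0$ is a regular value.

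So $\gamma_n$ is an orbit of the homogeneous flow, and it starts over $\{f=z_n\}$. Parametrize these level sets by embeddings $\phi_n\to\phi_0$, and let $\Lambda_n:=\psi_T\circ\Lambda_{\phi_n}$. If $\gamma_n$ starts over $\phi_n(x_n)$, then $F_n(x_n,t)=p_n$.

We now compute the index. Since $\lambda$ is preserved and restricts to $\dd f\ne0$ on $L_0$, each $L_s$ is transverse to the coisotropic hyperplane $\ker\lambda$. The symplectic reduction of $\ker\lambda$ is the contact hyperplane. The reduction of $L_s$ is the tangent plane at $x_n$ of the moving Legendrian surface. The vertical subspace lies in $\ker\lambda$ and reduces to the plane $\{v=0\}$. The Maslov index is invariant under such a reduction \cite{V1}, so the path of Legendrian planes has index zero relative to $\{v=0\}$.

Choose the angles in \eqref{eq:basis} continuously along this path. They start in $(0,\pi)$ and end at $\theta_i-t$, where $\theta_1,\theta_2$ are angles of $\Lambda_n$ at $x_n$ with $\theta_1+\theta_2=\beta_n(x_n)$. The index counts with sign the passages of the angles through $\pi\Z$. Hence
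\[
\Bigl\lfloor\frac{\theta_1-t}{\pi}\Bigr\rfloor+\Bigl\lfloor\frac{\theta_2-t}{\pi}\Bigr\rfloor=0 .
\]
This implies $J_n(x_n,t)\ge0$ and $0\le\beta_n(x_n)-2t\le2\pi$. We conclude by passing to a limit point of $(x_n)$.
\end{proof}

\begin{lemma}\label{lem:uH}
For every $p$ there is exactly one $t=:u_H(p)$ with $f_t(p)=0$, and the function $u_H$ is $1$-Lipschitz. If $H'$ is $H$ followed, for unit time, by a contact Hamiltonian of absolute value at most $\delta$, then $|u_{H'}-u_H|\le\delta$.
\end{lemma}

\begin{proof}
Suppose that $|h_s|\le C$. By monotonicity and (b),
\[
\Sel_{(t+CT)|\xi|}f\le f_t\le\Sel_{(t-CT)|\xi|}f .
\]
Thus $f_t\le f$ for $t\ge CT$ and $f_t\ge f$ for $t\le-CT$. The function $f$ takes both signs, and by Lemma~\ref{lem:maslov} $f_t$ has no zeros when $|t|$ is large. It follows that $f_t<0$ everywhere for $t\gg0$ and $f_t>0$ everywhere for $t\ll0$.

The zeros of $t\mapsto f_t(p)$ therefore form a nonempty interval, which is contained in
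\[
Z_p:=\{t:F(x,t)=p\text{ for some }x\}.
\]
If $F(x,t)=p$, then $x$ is a critical point of $\langle p,a\rangle$ with value $\cos t$. By Sard's theorem $Z_p$ has measure zero, so the interval is a point. By uniqueness, $u_H(p)$ is continuous in $p$, and jointly so along smooth families of $H$.

The functions $f'_t$ associated with $H'$ satisfy $f_{t+\delta}\le f'_t\le f_{t-\delta}$, again by monotonicity and (b). This gives $|u_{H'}-u_H|\le\delta$.

Finally let $\dist(p,q)=\delta$. Identifying $\R^4$ with the quaternions, write $q=e^Ap$ with $A$ imaginary and $|A|=\delta$. Left multiplication by $e^{sA}$ is a contact isotopy of $\Stief$ whose Hamiltonian $\langle b,Aa\rangle$ is bounded by $\delta$. Let $u^s$ be the function associated with $H$ followed by this isotopy up to time $s$. Then $u^s(e^{sA}p)$ is continuous in $s$ and lies in $Z_p$, so it is constant. Hence
\[
|u_H(p)-u_H(q)|=|u^1(q)-u_H(q)|\le\delta.\qedhere
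\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:legendrian}]
We work in the component of $\Leg_g$ containing $\Lambda_{\phi_0}$. Every isotopy of Legendrian embeddings extends to a contact isotopy \cite[Section 2.6]{Ge}. Thus the pairs $(\Lambda,\beta)$ obtained as above form a covering space of this component. Define
\[
u_{\Lambda,\beta}:=\inf\{u_H:H\text{ leads to }(\Lambda,\beta)\}.
\]
All these functions $u_H$ are $1$-Lipschitz and have their graphs in the compact set $\mathcal K(\Lambda,\beta)$. The same is therefore true of $u=u_{\Lambda,\beta}$.

Near a regular value of $F$, the set $\{(F(x,t),t)\}$ is a locally finite union of graphs of smooth functions $t_i$, and $\nabla t_i=\partial_tF$. We have $\nabla u=\nabla t_i$ almost everywhere on $\{u=t_i\}$. By Sard's theorem, $u$ is a selector with $\sigma\equiv1$.

By the Legendrian neighborhood theorem, two nearby pairs are carried to each other by small contact isotopies. Lemma~\ref{lem:uH} then shows that $u_{\Lambda,\beta}$ is continuous in $(\Lambda,\beta)$.

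Following $H$ by the geodesic flow for time $\pm2\pi$ leaves $\Lambda$ unchanged, and replaces $\beta$ by $\beta\mp4\pi$ and $u_H$ by $u_H\mp2\pi$. So, modulo constants, $u_{\Lambda,\beta}$ depends only on $\Lambda$ and on $\beta$ modulo $4\pi$. Since $\Lambda$ determines $\beta$ modulo $2\pi$, these data form a cover with one or two sheets. If there is one sheet, we use the trivial double cover.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:legendrian}]
Inequality \eqref{eq:legendrian} follows from Proposition~\ref{prop:legendrian} and Lemma~\ref{lem:density}. If equality holds, apply Proposition~\ref{prop:polarization} to a constant sequence. Since $\Sigma$ is connected and $\V^+\ne0$, we get $k\equiv1$. Then $g=0$ by \eqref{eq:degree}, and $G(\Sigma)=\Gamma_{p_0}$ by \eqref{eq:bubble}.
\end{proof}

\section{Optimality and construction of families}\label{sec:optimality}

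\subsection{Almost optimal admissible families}

For $x=(x',x'')\in\R^2\times\R^2$ write $x^*=(x',-x'')$ and $Q(x)=\langle x,x^*\rangle$. The Clifford torus is $T=\Sp^3\cap\{Q=0\}$. For $v$ in the open unit ball $B^4$, let $h=1-|v|^2$ and consider, as in \cite{MN}, the M\"obius transformation
\[
\Phi_v(x)=h\,\frac{x-v}{|x-v|^2}-v .
\]
Put $T_v:=\Phi_v(T)$. By \eqref{eq:AGW} and the conformal invariance of $\mathcal W$, we have $\AG(T_v)\le4\pi^2$. Define $\tau(v)\in(-\frac\pi2,\frac\pi2)$ and $p_0(v)\in\R^4$ by
\[
\tan\tau(v)=\frac{Q(v)}{h},\qquad p_0(v)=v^*\cos\tau(v)+v\sin\tau(v).
\]

\begin{lemma}\label{lem:cyclides}
Suppose that $v_j\to v\in\Sp^3$ and $\tau(v_j)\to\tau$. Then $p_0:=\lim p_0(v_j)$ is a unit vector, and $T_{v_j}$ converges to the possibly degenerate sphere
\[
S=\{z\in\Sp^3:\langle z,p_0\rangle=-\sin\tau\}\ni-v
\]
in the Hausdorff distance, and smoothly away from $-v$. Moreover $\AG(T_{v_j})\to8\pi$.
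\end{lemma}

\begin{proof}
For $v\in B^4$ and $w=z+v$ we have $\Phi_v^{-1}(z)=hw/|w|^2+v$. Hence $T_v$ is the zero set of
\[
z\longmapsto\frac{h^2Q(w)+2h|w|^2\langle w,v^*\rangle+|w|^4Q(v)}{\sqrt{h^2+Q(v)^2}} .
\]
In the limit, $|v|=1$ and $Q(v)\cos\tau=0$. This gives $|p_0|=1$ and $\langle v,p_0\rangle=\sin\tau$, and the functions above converge smoothly to $2|z+v|^2(\langle z,p_0\rangle+\sin\tau)$. The first claim follows.

Let $\ell_v=h/|x-v|^2$ be the conformal factor of $\Phi_v$. On $T_v$ we have $|\kappa_1-\kappa_2|=2/\ell_v$, so
\[
\int\sqrt{1-k^2}\,\dd\mu=\int_{T_v}|\kappa_1-\kappa_2|\,\dd\mathcal H^2=2\int_T\ell_v\,\dd\mathcal H^2 .
\]
This tends to zero along $v_j$, because $\ell_{v_j}\to0$ almost everywhere and $\int_T\ell_v^2\le\mathcal W(T_v)=2\pi^2$.

The Dupin cyclides $T_v$ are taut \cite{CR}, so almost every height function on them has four critical points. Equivalently, $F$ restricted to $\Sigma\times[0,2\pi)$ covers almost every point of $\Sp^3$ four times. As $\int_0^{2\pi}J\,\dd t=\pi k$, we get $\pi\int|k|\,\dd\mu\le8\pi^2$. Since $1\le|k|+\sqrt{1-k^2}$, it follows that $\limsup\AG(T_{v_j})\le8\pi$. The opposite bound is \eqref{eq:OR}.
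\end{proof}

\begin{prop}\label{prop:upper}
For every $g\ge1$ and $\eta>0$ there is an admissible family in $\Emb_g$ whose areas are at most $4\pi^2+4\pi(g-1)+\eta$. For $g=1$ the family $(T_v)$ itself is admissible.
\end{prop}

\begin{proof}
\emph{Step 1: adding handles.} For $g=1$ let $\Sigma_v:=T_v$. For $g\ge2$ we use the handle from \cite[proof of Lemma 4.2]{OR}, which is a graph over the plane with two discs replaced by an annulus of nonpositive curvature. Placing $g-1$ copies side by side gives a smooth embedded surface $N\subset\R^3$ of genus $g-1$. It agrees with $\{x_3=0\}$ outside a compact set, and its Gauss curvature $K$ is nonpositive near every point where the normal is horizontal.

Let $N_s$ be the image of $N$ under $(x_1,x_2,x_3)\mapsto(x_1,x_2,sx_3)$. This map preserves the sign of $K$. Near the closure of $\{K>0\}$ the surface is locally a graph, so $\int_{N_s}K_+\to0$ as $s\to0$. By Gauss--Bonnet,
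\[
\int_{N_s}|K|\longrightarrow4\pi(g-1).
\]

Fix $x_0\in T$. Take normal coordinates at $\Phi_v(x_0)$ adapted to the tangent plane of $T_v$ and depending smoothly on $v$, and dilate them by $1/r$. Near the origin, $T_v$ is the graph of a function $f_{v,r}$ which tends to zero in $C^\infty_{\mathrm{loc}}$ as $r\to0$. Over a fixed large disc, replace this graph by the image of $N_s$ under the shear $x_3\mapsto x_3+f_{v,r}(x_1,x_2)$.

As $r\to0$, the Gauss map area of the removed disc tends to zero, and that of the inserted piece tends to $\int_{N_s}|K|$. Both limits are locally uniform in $(v,s)$. We can therefore choose smooth positive functions $s(v)$ and $r(v)$ so that:
\begin{itemize}
\item the resulting surface $\Sigma_v$ is embedded and agrees with $T_v$ outside $B_{1-|v|}(\Phi_v(x_0))$;
\item the removed disc has Gauss map area at most $1-|v|$;
\item $\AG(\Sigma_v)\le\AG(T_v)+4\pi(g-1)+\eta(1-|v|)$.
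\end{itemize}
As $B^4$ is contractible, the surfaces $\Sigma_v$ are the images of a smooth family of embeddings of $\Sigma$.

\emph{Step 2: the boundary.} Let $X$ be the closure of the set
\[
\{(v,\cos\tau(v),\sin\tau(v),\Phi_v(x_0)):v\in B^4\},
\]
and let $\partial X$ be its part over $|v|=1$. This is a pair of compact semialgebraic sets, hence of polyhedra, and $X\setminus\partial X\cong B^4$ is dense. Let $\zeta$ generate $H_4(X,\partial X)\cong\Z$.

Suppose that $v_j$ tends to a point $(v,\cos\tau,\sin\tau,q)$ of $\partial X$. By Lemma~\ref{lem:cyclides}, Theorem~\ref{thm:OR} applies to every subsequence of $T_{v_j}$ and of $\Sigma_{v_j}$, with the sphere $S$ of that lemma. For $T_{v_j}$ the concentration point must be $-v$. By Step 1, the concentration points of $\Sigma_{v_j}$ are then $-v$ and $g-1$ copies of $q$. Thus the limit varifold depends only on the point of $\partial X$, and the Gauss varifolds extend continuously to $X$. The polarization on $\partial X$ is $R_{p_0}$.

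\emph{Step 3: the degree.} The map $p_0$ extends continuously to $X$ and sends $\partial X$ into $\Sp^3$. In $B^4$ it is a positive multiple of
\[
hv^*+Q(v)v=\bigl((1-2|v''|^2)\,v',\,-(1-2|v'|^2)\,v''\bigr).
\]
Its only zero in $B^4$ is the origin, where the local degree is one. Hence $(p_0)_*\partial\zeta=\pm[\Sp^3]$, and the polarization has degree $\pm2$.
\end{proof}

\subsection{Legendrian regular homotopy classes}

\begin{proof}[Proof of Theorem~\ref{thm:flexible}]
The lower bound follows from \eqref{eq:degree} and $|k|\le1$.

For the upper bound we use the $h$-principle for Legendrian immersions, in its parametric and relative forms \cite[Chapter 16]{EM}. It identifies their regular homotopy classes with the homotopy classes of formal data. These consist of a map $\Sigma\to\Stief$ and a complex isomorphism from $T\Sigma\otimes\C$ to the pullback of the contact bundle.

Maps from $\Sigma$ to $\Stief\cong\Sp^3\times\Sp^2$ are classified by the integral of $\Omega$. The bundle $T\Sigma\otimes\C$ is trivial, and maps $\Sigma\to\mathsf U(2)$ are classified by their determinant. Consequently, a Legendrian immersion is regularly homotopic to $\Lambda_\phi$ as soon as it satisfies \eqref{eq:degree} and its angle $\beta$ has a real-valued lift. We construct such immersions with area close to $4\pi|d|$, where $d=1-g$.

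We first construct a sphere on which $\Omega$ has integral $4\pi d$. If $d=0$, take a Legendrian Whitney sphere in a Darboux chart $J^1\R^2$ and shrink it by the contact dilations $(q,\xi,z)\mapsto(rq,r\xi,r^2z)$.

If $d\ne0$, identify a neighborhood of the Legendrian fiber $\{p\}\times(\Sp^3\cap p^\perp)$ with a neighborhood of the zero section of $J^1\Sp^2$. Let $\varpi:\Sp^2\to\Sp^2$ be a rational map of degree $|d|$ with simple branch points, and write $\varpi=w^2$ near each of them. Choose a smooth function $z$ on $\Sp^2$ which equals $\operatorname{Re}w^3$ near these points. The covector field $\xi$ along $\varpi$ defined by $\varpi^*\xi=\dd z$ is smooth, since near a branch point it is $\frac32\operatorname{Re}(w\,\dd q)$, where $q=w^2$ is the coordinate of the target. Thus $(\varpi,r\xi,rz)$ is a Legendrian immersion for $r>0$, and its area tends to $4\pi|d|$ as $r\to0$. We orient it so that $\Omega$ has integral $4\pi d$.

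It remains to add genus. Let $\Sigma^\circ$ be $\Sigma$ minus a disc, and identify a collar of its boundary with a collar of a disc in the zero section of $J^1\R^2$. The resulting isomorphism $T\Sigma^\circ\otimes\C\to\C^2$ over the collar extends to $\Sigma^\circ$ with positive determinant, because $\mathsf{SU}(2)$ is simply connected. The relative $h$-principle gives a Legendrian immersion $\Sigma^\circ\to J^1\R^2$ which agrees with the zero section near the boundary and has zero Maslov class.

Shrink this piece by a contact dilation and insert it in place of a small disc of the sphere. The area changes arbitrarily little, and the integral of $\Omega$ does not change. The angle $\beta$ lifts to $\R$, since $H_1(\Sigma)$ is generated by loops in $\Sigma^\circ$.
\end{proof}

\section{The lower bound for the width}\label{sec:lower}

\subsection{Families of functions on the sphere}

Let $\mathcal U$ be the space of Lipschitz functions on $\Sp^3$ with mean zero and $|\nabla u|=1$ almost everywhere, with the uniform distance. Convergence in $\mathcal U$ implies convergence in $H^1$, since the gradients converge weakly and have constant norm. The functions $d_p:=\dist(\cdot,p)-\frac\pi2$ form a compact subset $\mathcal D\subset\mathcal U$. For $u$ near $\mathcal D$ we define the \emph{center}
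\[
c(u):=-\frac{\int u(q)\,q\,\dd q}{\bigl|\int u(q)\,q\,\dd q\bigr|}\in\Sp^3,
\]
so that $c(d_p)=p$. The following is a version for functions of the five-parameter theorem of \cite{MN}, with an arbitrary parameter space.

\begin{thm}\label{thm:waist}
For every $L<2\pi^2$ there is $\delta>0$ with the following property. Let $(Y,Z)$ be a pair of compact polyhedra and let $u:Y\to\mathcal U$ be continuous. Suppose that
\[
(u_y)_\#\vol\le L\,\dd t\quad\text{for }y\in Y,\qquad \dist(u_y,\mathcal D)\le\delta\quad\text{for }y\in Z .
\]
Then $(c\circ u)_*\partial\zeta=0$ in $H_3(\Sp^3;\Z)$ for every $\zeta\in H_4(Y,Z;\Z)$.
\end{thm}

The proof uses the normalized Allen--Cahn energy
\[
E_\eps(w):=\frac{3}{2\sqrt2}\int_{\Sp^3}\frac\eps2|\nabla w|^2+\frac{(1-w^2)^2}{4\eps},\qquad w\in H^1(\Sp^3).
\]
The quartic term is subcritical in dimension three. So $E_\eps$ is smooth, satisfies the Palais--Smale condition, and has Fredholm Hessians. Its critical points are smooth and satisfy $|w|\le1$. We need the following known results.

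\begin{enumerate}[(A)]
\item \cite{Mo} If $\eps_j\to0$ and $E_{\eps_j}(w_j)$ is bounded, then a subsequence converges in $L^1$ to $2\cdot\mathbf 1_U-1$, where $U$ has perimeter at most $\liminf E_{\eps_j}(w_j)$.
\item \cite{HT,Gu} If moreover the $w_j$ are critical points, then along a subsequence their energy measures converge to the weight of a stationary integral (unoriented) $2$-varifold. Its multiplicity is odd almost everywhere on the reduced boundary $\partial^*U$, and even almost everywhere else.
\item \cite{Ga,Hi1} If in addition the $w_j$ have Morse index at most $n$, then so does the regular part of this varifold.
\item \cite{Ur} A closed connected orientable minimal surface in $\Sp^3$ of index at most five is a great sphere or a Clifford torus.
\item \cite{V2}, \cite[Chapter 10]{Gh} Let $B\subset H^1(\Sp^3)$ be compact, and let $e$ be the infimum of $\max E_\eps$ over the chains representing a given class in $H_n(H^1(\Sp^3),B)$. If $e>\max_BE_\eps$, then there is a critical point with energy $e$ and Morse index at most $n$.
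\end{enumerate}

Define the moments
\[
\mathbf m(w):=\Bigl(\int w,\ \int w(q)\,q\,\dd q\Bigr)\in\R\times\R^4 .
\]

\begin{lemma}\label{lem:moments}
There is $\kappa>0$ such that, for all small $\eps$, $\mathbf m(w)=0$ implies $E_\eps(w)\ge4\pi+2\kappa$.
\end{lemma}

\begin{proof}
Otherwise (A) gives a set $U$ with half the volume of $\Sp^3$, perimeter at most $4\pi$, and $\int_Uq\,\dd q=0$. By the equality case of the isoperimetric inequality $U$ is a hemisphere, which contradicts the last condition.
\end{proof}

\begin{lemma}\label{lem:gap}
Let $L<2\pi^2$. For all small $\eps$, the functional $E_\eps$ has no critical point with index at most five and energy in $[4\pi+2\kappa,L]$.
\end{lemma}

\begin{proof}
Otherwise (B) gives a stationary integral varifold $W$ with mass in $(4\pi,2\pi^2)$. By the monotonicity formula for the cone over $W$, its density is everywhere at most $\|W\|(\Sp^3)/4\pi<2$. Hence $W$ is $\partial^*U$ with multiplicity one.

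Let $C$ be a tangent cone of $W$. It is a cone over a geodesic net in $\Sp^2$ \cite{AA}, and it has density less than $2$ everywhere. So the edges have multiplicity one, and every vertex is a triple junction.

Along a subsequence, the corresponding rescalings of $\mathbf 1_U$ converge to a function which is locally constant off the support of $C$. By Allard's theorem \cite{Al}, near a regular point of $C$ the rescalings of $W$ are single graphs, with the rescaled set on exactly one side. The limit function therefore switches between $0$ and $1$ across every sheet of $C$. This is impossible around a triple junction.

Thus $C$ is a plane of multiplicity one, and by Allard's theorem $W$ is a smooth embedded minimal surface. It is connected because its area is less than $8\pi$. By (C) and (D) its area is $4\pi$ or $2\pi^2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:waist}]
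Fix $\eps$ such that the two lemmas hold. For $u\in\mathcal U$ and $t\in I:=[-\infty,\infty]$ let
\[
w_{u,t}:=\tanh\frac{u-t}{\sqrt2\,\eps}.
\]
This defines a continuous map $\mathcal U\times I\to H^1$, with $w_{u,\pm\infty}=\mp1$. Since $|\nabla u|=1$, the energy density of $w_{u,t}$ is $\varphi(u-t)$ for a fixed function $\varphi\ge0$ with $\int_\R\varphi=1$. Therefore
\begin{equation}\label{eq:energy}
E_\eps(w_{u_y,t})\le L\qquad\text{and}\qquad E_\eps(w_{d_p,t})\le4\pi .
\end{equation}
By symmetry,
\[
\mathbf m(w_{d_p,t})=(m_0(t),-m_1(t)\,p),
\]
where $m_1>0$ on $\R$, $m_1(\pm\infty)=0$ and $m_0(\pm\infty)=\mp2\pi^2$. In particular this vector never vanishes. As $\mathcal D\times I$ is compact, we can choose $\delta>0$ such that, whenever $\dist(u,\mathcal D)\le\delta$ and $t\in I$,
\begin{equation}\label{eq:delta}
E_\eps(w_{u,t})\le4\pi+\kappa,\qquad |\mathbf m(w_{u,t})-\mathbf m(w_{d_{c(u)},t})|<|\mathbf m(w_{d_{c(u)},t})| .
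\end{equation}

Suppose that $(c\circ u)_*\partial\zeta\ne0$. Let $Z':=(Z\times I)\cup(Y\times\partial I)$, and let $B$ be the image of $Z'$ under $(y,t)\mapsto w_{u_y,t}$. By \eqref{eq:delta}, $E_\eps\le4\pi+\kappa$ on $B$. Also by \eqref{eq:delta}, the map $(y,t)\mapsto\mathbf m(w_{u_y,t})$ on $Z'$ is homotopic in $\R^5\setminus\{0\}$ to
\[
(y,t)\longmapsto(m_0(t),-m_1(t)\,c(u_y)).
\]
Up to homotopy this is the suspension of $-c\circ u$. It therefore sends $\partial(\zeta\times I)$ to a nonzero element of $H_4(\R^5\setminus\{0\})$.

Consider the image of $\zeta\times I$ in $H_5(H^1(\Sp^3),B)$. By the previous paragraph, every chain representing it meets $\{\mathbf m=0\}$. By Lemma~\ref{lem:moments} and \eqref{eq:energy}, its min-max value lies in $[4\pi+2\kappa,L]$. Now (E) contradicts Lemma~\ref{lem:gap}.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:width} and~\ref{thm:legendrian}]
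Since $\Emb_g\subset\Imm_g\cap\Leg_g$, Proposition~\ref{prop:upper} gives the upper bound for all three widths. For the lower bound, let $(\Lambda_y)$ be an admissible family in $\Imm_g$ or in $\Leg_g$. We claim that
\begin{equation}\label{eq:claim}
L:=\sup_{y\in X\setminus\partial X}\rho(\Lambda_y)\ge2\pi^2 .
\end{equation}
By \eqref{eq:M} and \eqref{eq:rho}, this implies $\sup_y\Area(\Lambda_y)\ge4\pi^2+4\pi(g-1)$.

By Propositions~\ref{prop:immersions} and~\ref{prop:legendrian}, there are a double cover $\Pi:\hat X\to X\setminus\partial X$ and a continuous map $u:\hat X\to\mathcal U$ such that $u_{\hat y}$ is, up to a constant, a weak selector for $\Lambda_{\Pi(\hat y)}$. Lemma~\ref{lem:density} gives $(u_{\hat y})_\#\vol\le L\,\dd t$. By Proposition~\ref{prop:polarization}, if $\Pi(\hat y_j)\to y\in\partial X$, then
\begin{equation}\label{eq:boundary}
\dist(u_{\hat y_j},\mathcal D)\to0\qquad\text{and}\qquad R_{c(u_{\hat y_j})}\to\Pol(\V_y).
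\end{equation}

Suppose that $L<2\pi^2$, and take $\delta$ from Theorem~\ref{thm:waist}. Fix a retraction $r$ of a neighborhood of $\partial X$ onto $\partial X$. By \eqref{eq:boundary} there is a small closed polyhedral neighborhood $N$ of $\partial X$ such that, over $N\setminus\partial X$, the functions $u_{\hat y}$ are within $\delta$ of $\mathcal D$, and $R\circ c\circ u$ is so close to $\Pol\circ\V\circ r\circ\Pi$ that the two maps are homotopic.

Let $Y:=\overline{X\setminus N}$ and $Z:=Y\cap N$. By excision, the class $\zeta$ of Definition~\ref{def:admissible} gives $\zeta'\in H_4(Y,Z)$ with $r_*\partial\zeta'=\partial\zeta$. Its transfer $\hat\zeta\in H_4(\Pi^{-1}(Y),\Pi^{-1}(Z))$ satisfies $\Pi_*\hat\zeta=2\zeta'$. Thus
\[
(R\circ c\circ u)_*\partial\hat\zeta=2\,(\Pol\circ\V)_*\partial\zeta\ne0\qquad\text{in }H_3(\SO(3);\Z)\cong\Z .
\]
This contradicts Theorem~\ref{thm:waist} and proves \eqref{eq:claim}. The three widths are now determined, and the family $(T_v)$ attains the width for $g=1$.

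Finally, suppose that an admissible family in $\Imm_g$ attains the width, so that $\rho\le\M\le2\pi^2$ on it. The function $y\mapsto\rho(\Lambda_y)$ is continuous by Proposition~\ref{prop:immersions}, and $\M$ is close to $4\pi$ near $\partial X$. By \eqref{eq:claim}, some member $\Lambda_\phi$ of the family has $\rho=\M=2\pi^2$. Hence there is $t$ such that
\[
\max\{J_+(x,t),J_+(x,-t)\}=\frac{1+k(x)}2\qquad\text{for all }x\in\Sigma .
\]
For an immersion $k>-1$, because $|\theta_1-\theta_2|<\pi$. By \eqref{eq:Jplus}, $\beta$ takes values in the discrete set $\pi\pm2t+2\pi\Z$, so it is constant, say $\beta=\pi+2t_0$.

Then $J(\cdot,t_0)=\frac{1+k}2>0$, so $F(\cdot,t_0)$ is an immersion of area $\M=2\pi^2$. Its angles $\theta_i-t_0$ add up to $\pi$, which means that it is minimal. It is embedded because its area is less than $8\pi$ \cite{LY}. By \cite[Theorem B]{MN}, an embedded minimal surface of positive genus and area $2\pi^2$ is congruent to the Clifford torus. Thus $g=1$, and $\phi$ parametrizes a surface parallel to a Clifford torus, which is a product of circles.
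\end{proof}

\begin{rmk}\label{rmk:willmore}
The main theorems of \cite{MN} were used only for the equality case, and the values of the widths do not depend on them. Conversely, the Willmore inequality follows from Theorem~\ref{thm:waist}. Let $\phi$ be an embedding of genus $g\ge1$. By the elementary boundary analysis in \cite[Section 3]{MN}, the normalized signed distance functions of the surfaces $\Phi_v\circ\phi$ approach $\mathcal D$ as $|v|\to1$, and their centers define a map of degree $\pm g$. Theorem~\ref{thm:waist} and Lemma~\ref{lem:density} then give
\[
\mathcal W(\phi)\ge\sup_{v\in B^4}\M(\Lambda_{\Phi_v\circ\phi})\ge2\pi^2 .
\]
\end{rmk}

\end{document}
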